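# Stretched-Exponential Lifetime of Many-Body Localization in a Quasiperiodic Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work suggests that the interacting Aubry-André chain is many-body localized at infinite temperature when the hopping $g$ is small. Rigorous bounds on its lifetime have reached only quasi-polynomial times, of order $\exp[c\ln^{3/2}(1/g)]$. We prove localization up to the stretched-exponential time $\exp(g^{-a})$, for typical real-analytic potentials whose distance from the cosine may be as small as any prescribed power of $g$. Up to this time, the occupation of most sites is frozen in every initial state, uniformly in the chain length. At all times, the Lieb-Robinson velocity is at most $\exp(-g^{-a})$. For most phases, chains of up to $g^{-a}$ sites have a complete set of exact local integrals of motion. The golden-mean frequency is included, and no assumption on level statistics is made. The unperturbed cosine, and infinite times in the infinite chain, remain open.

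## I. Introduction

Interactions usually let a closed quantum system act as its own heat bath. Basko, Aleiner, and Altshuler argued that strong disorder can prevent this even at nonzero energy density [1]. The resulting many-body localized (MBL) phase is described by a complete set of local integrals of motion.

A single particle can also be localized by a deterministic potential, as in the Aubry-André (AA) model [2]. Iyer, Oganesyan, Refael, and Huse added nearest-neighbor interactions to that model and simulated chains of up to 20 sites [3]. At small hopping they found persistent memory of the initial density, a participation ratio that decays exponentially with the length, and a subthermal Rényi entropy. They proposed a quasiperiodic MBL phase, and a cold-atom experiment later observed the corresponding memory effect [4].

Simulations of this size cannot distinguish a phase from a long transient, and slow particle transport in this chain is still being debated [5]. It is therefore useful to know how long the memory can be proved to last.

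#### 1. Statement of the problem and summary of the results

We study the Hamiltonian of Ref. [3], with hopping $g$ and interaction $u$. We add to the cosine potential a small analytic correction made of higher harmonics, and we exclude a small fraction of such corrections. Once the correction is fixed, the chain is deterministic and exactly quasiperiodic. For small $g$ we prove the following, with an explicit exponent $a>0$.

- The occupation of most sites changes by $O(g^{1/4})$ in operator norm until time $\exp(g^{-a})$. All three signatures of Ref. [3] hold until then, however long the chain is.
- Around these sites the light cone is logarithmic out to distance $g^{-a}$. At large distances its velocity is at most $\exp(-g^{-a})$.
- For most phases, chains of length $L\le g^{-a}$ are localized at all energies and for all times.

The correction may have size $g^\gamma$ for any fixed $\gamma$, and $a$ does not depend on $\gamma$.

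The closest earlier results are those of McDonough, Lemm, and Lucas [6] and of Sun [7], which build on the quasi-localization method of Ref. [8]. For most frequencies, they obtain time scales up to $\exp[c\ln^{3/2}(1/g)]$ in a cosine potential. Both impose non-resonance on the *unperturbed* energies. A window of $r$ sites has $2^r$ such energies in a range of order $r$, so this approach must stop at $r=O(\ln(1/g))$ for any bounded potential. We impose non-resonance on *renormalized* energies and reach windows whose length is a power of $1/g$. The price is the analytic correction, which Refs. [6, 7] do not need. To our knowledge, ours is the first stretched-exponential lifetime proved for local memory in an interacting chain with an analytic quasiperiodic potential.

For independent random fields, Imbrie derived MBL from an assumption on level spacings [9]; see also Ref. [10]. De Roeck, Giacomin, Huveneers, and Prośniak proved unconditionally that resonance-free random segments are localized [11], which is the random counterpart of our third statement. Those proofs use the independence of the fields. Mastropietro treated the ground state of the interacting AA chain [12]. We take the idea of varying the potential within a parametric family from the work of Chan [13] and Chulaevsky [14]. Newton iteration with Lipschitz dependence on parameters is standard in KAM theory [15].

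#### 2. Organization of the paper

Section II states the theorem and introduces a norm on local operators. Section III nearly diagonalizes a non-resonant window. Section IV shows that most windows are non-resonant. Section V derives the dynamical consequences, and Section VI discusses the limits of the method. An estimate on the frequency is proved in the Appendix.

## II. Model and Methodology

### A. The Model and the Main Theorem

Consider hardcore bosons on the sites $0,\dots,L-1$ with open boundaries:
$$
H=\sum_j h_jn_j+u\sum_j n_jn_{j+1}+g\sum_j\big(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j\big),\qquad h_j=f(\theta+jk). \tag{1}
$$
The phase $\theta$ lies in $\mathbb T=\mathbb R/\mathbb Z$. The Jordan-Wigner transformation turns (1) into the same model for spinless fermions. We take
$$
f(\theta)=\cos2\pi\theta+\varepsilon\sum_{m\ge2}e^{-\rho m}\big(\xi_m\cos2\pi m\theta+\xi_m'\sin2\pi m\theta\big), \tag{2}
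$$
with $\rho>0$ and $\xi_m,\xi'_m\in[-1,1]$. Each such $f$ is real-analytic. "Probability" refers to the uniform product measure on the coefficients $\xi$.

Let $\|x\|_{\mathbb T}$ be the distance from $x$ to the nearest integer. We assume that, for some $\beta>0$,
$$
\|rk\|_{\mathbb T}\ge e^{-\beta r}\quad(r\ge1),\qquad\text{and}\qquad e^{2\pi ik}\text{ is transcendental}. \tag{3}
$$
This holds for almost every $k$. By the theorems of Liouville and of Gelfond and Schneider, it also holds for every algebraic irrational $k$, including the value $(\sqrt5-1)/2$ used in Ref. [3]. Define
$$
b=2\rho+4\beta+10,\qquad a=\frac1{80(6b+4)},\qquad K=\lfloor 2a\ln(1/g)\rfloor,\qquad \ell=2^K. \tag{4}
$$
Then $a<1/5000$, and $g^{-a}\le\ell\le g^{-2a}$ for small $g$. We write $O(t)=e^{iHt}Oe^{-iHt}$.

**Theorem.** *Fix $k,\beta$ satisfying (3), $\rho>0$, and $\gamma\ge1$. There is $g_0>0$ such that the following holds whenever $0<g\le g_0$, $|u|\le1/g$, and $g^\gamma\le\varepsilon\le1$. With probability at least $1-g^a$, there is an open set $\mathcal G\subset\mathbb T$ of measure at least $1-g^a$ with the properties below, for every $L$ and every $\theta$. Call a site $x$ good if $\theta+xk\in\mathcal G$, and let $O_1,O_2$ denote operators of norm at most one.*

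*(i) **Memory.** If $x$ is good and $|t|\le e^{\ell}$, then $\|n_x(t)-n_x\|\le5g^{1/4}$.*

*(ii) **Logarithmic light cone.** Let $x$ be good and let $w$ be an integer with $400\le w\le\ell$. If $O_1$ acts to the left of $x-w$ and $O_2$ to the right of $x+w$, then*
$$\|[O_1(t),O_2]\|\le4|t|\,g^{w/50}.$$

*(iii) **Velocity.** There is $d_0$, independent of $L$ and $\theta$, such that any $d\ge d_0$ consecutive sites include at least $(1-2g^a)d$ good ones. If $O_1$ and $O_2$ act on opposite sides of such a stretch, then for all $t$,*
$$\|[O_1(t),O_2]\|\le2\exp\Big(-\frac{d-e^{-\ell}|t|}{8\ell}\Big).$$

*(iv) **Exact localization.** If $L\le\ell$ and $\theta\in\mathcal G$, then $H$ has simple spectrum and is diagonalized by a unitary $\mathcal U$ with $\|\mathcal U-1\|\le2g^{1/4}$. For every $r\ge0$, the conserved operator $\tau_j=\mathcal U^\dagger n_j\mathcal U$ is within $3g^{(r+1)/20}$ of an operator supported on $[j-r,j+r]$. In particular, $\|n_j(t)-n_j\|\le8g^{1/4}$ for all $j$ and all $t$.*

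The exceptional coefficients and the set $\mathcal G$ may depend on $g$, $u$, and $\varepsilon$. Below, $g$ is always small enough in terms of $k,\beta,\rho,\gamma$, and constants $C$ depend only on these four numbers.

### B. Local Expansions

Fix an interval $\Lambda$. Let $H_\Lambda$ be (1) restricted to $\Lambda$, and let $E$ be its diagonal part. Until Section IV, the fields $h$ are free parameters in a set $\Omega\subset\mathbb R^\Lambda$.

For a configuration $\sigma\in\{0,1\}^\Lambda$ and a set $S\subset\Lambda$, let $\sigma^S$ be $\sigma$ with the sites of $S$ flipped. Put $X_S|\sigma\rangle=|\sigma^S\rangle$. We say that $S$ is *padded* in an interval $I\subset\Lambda$ if $I$ contains $S$ and all neighbors of $S$ in $\Lambda$. In that case $E(\sigma^S)-E(\sigma)$ depends only on the occupations and fields in $I$.

For a real function $v(\sigma,h)$ that depends on $\sigma$ only through the sites of $I$, set
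$$
|v|_I=\sup|v|+\mathrm{Lip}_I(v).
$$
Here $\mathrm{Lip}_I(v)$ is the least constant such that
$$
|v(\sigma,h)-v(\sigma,h')|\le \mathrm{Lip}_I(v)\max_{i\in I}|h_i-h_i'|\qquad\text{for all }\sigma\text{ and all }h,h'\in\Omega .
$$
A function with finite norm therefore depends only on the fields in $I$. The norm is submultiplicative and is invariant under flips. It does not increase when $I$ is enlarged or $\Omega$ is shrunk.

An *expansion* is a family $V=(v_{I,S})$, with $S$ padded in $I$. It represents the operator $\sum X_Sv_{I,S}$, which we also call $V$. For $\mu\ge0$ define
$$
\|V\|_\mu=\sum_{I,S}e^{\mu|I|}\,|v_{I,S}|_I .
$$
This bounds the operator norm. We call $V$ *diagonal* if only $S=\emptyset$ occurs, and *off-diagonal* if $S=\emptyset$ does not occur. We call it *symmetric* or *antisymmetric* if every coefficient obeys $v_{I,S}(\sigma^S)=\pm v_{I,S}(\sigma)$. The operator is then Hermitian or anti-Hermitian, respectively.

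Terms on disjoint intervals commute. If $I$ and $I'$ overlap, then
$$
[X_Sv,X_{S'}v']=X_{S\triangle S'}\big(v(\sigma^{S'})v'(\sigma)-v'(\sigma^S)v(\sigma)\big).
$$
We assign this term to $I\cup I'$, in which $S\triangle S'$ is padded. This defines the commutator of two expansions, and
$$
\|[V,V']\|_\mu\le2\|V\|_\mu\|V'\|_\mu. \tag{5}
$$
The commutator of an antisymmetric expansion with a symmetric one is symmetric.

## III. Diagonalizing a Non-Resonant Window

### A. One Newton Step

Suppose that the Hamiltonian has been brought to the form $E+Z+V$. Here $Z=(z_Y)$ is diagonal, with $Y$ running over intervals, and $V$ is symmetric and off-diagonal. For nonempty $S$ padded in an interval $J$, define the truncated energy denominator
$$
F^J_S(\sigma)=E(\sigma^S)-E(\sigma)+\sum_{Y\subset J}\big(z_Y(\sigma^S)-z_Y(\sigma)\big). \tag{6}
$$
It depends only on the occupations and fields in $J$, and $F^J_S(\sigma^S)=-F^J_S(\sigma)$.

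**Lemma 1.** *Let $0<\delta\le1$, $B\ge0$, and $\mu'=\mu-6B-4\ge0$. Suppose that $\|Z\|_\mu\le\frac14$ and $y:=16\delta^{-6}\|V\|_\mu\le1$ on $\Omega$. Let $\Omega'$ be the subset of $\Omega$ on which*
$$
|F^J_S(\sigma)|>\delta e^{-B|J|}\qquad\text{for all }J,S,\sigma. \tag{7}
$$
*Then on $\Omega'$ there are an antisymmetric expansion $A$ and a symmetric expansion $W$ such that*
$$
e^A(E+Z+V)e^{-A}=E+Z+W,\qquad\|A\|_{\mu'}\le y/2,\qquad\|W\|_{\mu'}\le y\|V\|_\mu .
$$

*Proof.* We have $\mathrm{Lip}_J(F^J_S)\le|J|+1$. By (7), on $\Omega'$,
$$
|1/F^J_S|_J\le M_J:=2\delta^{-2}e^{(2B+1)|J|}.
$$
The full denominator $F^\Lambda_S$ is not local, so we telescope its reciprocal in both directions.

Fix a term $(I,S)$ of $V$. Let $J\subset\Lambda$ be obtained by adding $r$ sites to the left of $I$ and $r'$ sites to its right. Write $F_{r,r'}=F_S^J$, and define
$$
\psi_{I,J,S}=\frac1{F_{r,r'}}-\frac1{F_{r-1,r'}}-\frac1{F_{r,r'-1}}+\frac1{F_{r-1,r'-1}},
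$$
omitting fractions with a negative index. Then $\sum_{J\supset I}\psi_{I,J,S}=1/F^\Lambda_S$.

An interval $Y$ contributes to $F_{r,r'}-F_{r-1,r'}$ only if it meets $S$ and contains the left end of $J$. It then has more than $r$ sites, so
$$
|F_{r,r'}-F_{r-1,r'}|_J\le\tfrac12e^{-\mu r}.
$$
The analogous bound holds on the right. Only $Y=J$ contributes to the mixed second difference of $F_{r,r'}$, whose norm is therefore at most $\frac12e^{-\mu(r+r')}$.

For $r,r'\ge1$, denote the four denominators in $\psi$, in order, by $F,F',G,G'$. Then
$$
\psi=\frac{(F'-F)-(G'-G)}{FF'}+(G'-G)\left(\frac{G-F}{FF'G}+\frac{G'-F'}{F'GG'}\right).
$$
It follows that
$$
|\psi_{I,J,S}|_J\le M_J^3\,e^{-\mu(|J|-|I|)}. \tag{8}
$$
The same bound follows directly from the first differences when $r=0$ or $r'=0$.

Let $A$ have the coefficients $a_{J,S}=\sum_{I\subset J}v_{I,S}\,\psi_{I,J,S}$. These are antisymmetric. Since $\sum_{J\supset I}e^{-|J|}\le e^{-1}(1-e^{-1})^{-2}<1$, the bound (8) gives
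$$
\|A\|_{\mu'}\le8\delta^{-6}\sum_{I,S}e^{\mu|I|}|v_{I,S}|_I\sum_{J\supset I}e^{-|J|}\le y/2 .
$$
As an operator, $A=\sum X_Sv_{I,S}/F^\Lambda_S$, so $[A,E+Z]=-V$. Expanding the conjugation yields
$$
W=\sum_{q\ge1}\Big(\frac1{q!}-\frac1{(q+1)!}\Big)\,\mathrm{ad}_A^q\,V .
$$
The numerical coefficients are positive and sum to one. By (5) and $y\le1$, we get $\|W\|_{\mu'}\le y\|V\|_\mu$. ∎

Each step squares the error and lowers the decay rate $\mu$ by $6B+4$. The initial rate is of order $\ln(1/g)$, so with $B$ fixed we can afford of order $\ln(1/g)$ steps. This is the source of the stretched exponential.

### B. The Iteration

Let $|\Lambda|\le2\ell+1$. We use special thresholds in the first few steps to accommodate very small $\varepsilon$. Let $p_0$ be the least integer with $2^{p_0}\ge72\gamma$, and let $\ell_0=\lceil240p_0\gamma\rceil$. Both are independent of $g$. Put
$$
(\delta_p,B_p)=\begin{cases}\big(g^{1/50},\ b+\frac{\gamma}{\ell_0}\ln\frac1g\big),&p<p_0,\\[2pt] \big(g^{\gamma+1/50},\ b\big),&p\ge p_0.\end{cases} \tag{9}
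$$
Set $\mu_0=\frac1{10}\ln(1/g)$ and $\mu_{p+1}=\mu_p-6B_p-4$. The total loss in $K$ steps is at most
$$
K(6b+4)+\frac{6p_0\gamma}{\ell_0}\ln\frac1g\le\Big(\frac1{40}+\frac1{40}\Big)\ln\frac1g .
$$
Hence $\mu_p\ge\mu_*:=\frac1{20}\ln(1/g)$ for all $p\le K$.

Start from $\Omega_0=\mathbb R^\Lambda$ and $Z_0=0$. Let $V_0$ be the hopping, with the bond $(j,j+1)$ assigned to the interval $[j-1,j+2]\cap\Lambda$. Then $\|V_0\|_{\mu_0}\le|\Lambda|g^{3/5}$.

Given $\Omega_p,Z_p,V_p$, let $\Omega_{p+1}\subset\Omega_p$ be defined by (7) with the parameters $(\delta_p,B_p)$. Lemma 1 supplies $A_p$ and $W_p$. Let $V_{p+1}$ be the off-diagonal part of $W_p$, and add the diagonal part to $Z_p$ to obtain $Z_{p+1}$.

We check the hypotheses of Lemma 1 by induction. The numbers $y_p=16\delta_p^{-6}\|V_p\|_{\mu_p}$ satisfy
$$
y_0\le16|\Lambda|g^{12/25}\le g^{1/3},\qquad y_{p+1}\le(\delta_p/\delta_{p+1})^6\,y_p^2 .
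$$
The prefactor equals one except when $p+1=p_0$, where it equals $g^{-6\gamma}$. Since $2^{p_0}/3-6\gamma\ge2^{p_0}/4$, we obtain, for all $p\le K$,
$$
y_p\le g^{2^p/4},\qquad\|Z_p\|_{\mu_p}\le\sum_{q<p}y_q^2\le g^{1/2}. \tag{10}
$$

We say that $\Lambda$ is *non-resonant* if $h\in\Omega_{K+1}$. All coefficient functions are continuous and the inequalities (7) are strict, so each $\Omega_p$ is open. For a non-resonant window, the unitary $U=e^{A_{K-1}}\cdots e^{A_0}$ satisfies
$$
UH_\Lambda U^\dagger=E+Z_K+V_K,\qquad\|V_K\|\le g^{\ell/4},\qquad\|U-1\|\le\sum_p\|A_p\|_{\mu_*}\le g^{1/4}. \tag{11}
$$

This unitary also preserves locality. Let $O$ be a single term on an interval $I_0$, with coefficient of norm at most one. By (5) and (11), $UOU^\dagger$ and $U^\dagger OU$ have expansions of $\mu_*$-norm at most $2e^{\mu_*|I_0|}$. Every interval in these expansions contains $I_0$. Consequently,
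$$
\text{the terms with }|I|\ge s\text{ have total norm at most }2g^{(s-|I_0|)/20}. \tag{12}
$$

## IV. Measuring the Resonant Set

We now set $h_j=f(\theta+jk)$. The key point is that the harmonics in (2) can move one field in a window while leaving the other fields of that window unchanged. This costs a factor that is only exponential in the window length.

Fix $\Lambda$, a step $p\le K$, and $J,S,\sigma$ as in (7). Let $\mathcal B$ be the event that $h\in\Omega_p$ and $|F^J_S(\sigma)|\le\delta_pe^{-B_p|J|}$, where $F$ is built from $Z_p$.

**Lemma 2.** *For every $\theta$,*
$$
\mathbb P(\mathcal B)\le3\,\varepsilon^{-1}\delta_p\,e^{-(B_p-b+2)|J|}.
$$

*Proof.* Choose $j\in S$. Let $\zeta_l=e^{2\pi i(\theta+lk)}$, and define
$$
Q(\zeta)=\Big(\frac{\zeta}{\zeta_j}\Big)^2\prod_{l\in J\setminus\{j\}}\frac{\zeta-\zeta_l}{\zeta_j-\zeta_l}.
$$
The function $q(\phi)=\operatorname{Re}Q(e^{2\pi i\phi})$ contains only the harmonics $2,\dots,|J|+1$. It equals one at $\phi=\theta+jk$ and vanishes at $\phi=\theta+lk$ for all other $l\in J$.

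We have $|\zeta_j-\zeta_l|\ge4\|(l-j)k\|_{\mathbb T}$. Apply the estimate (A1) of the Appendix on each side of $j$. It shows that the absolute values of the coefficients of $Q$ sum to at most $e^{(4\beta+8)|J|}$. Thus the variation $f\mapsto f+sq$ is a translation $\xi\mapsto\xi+s\nu$ in $N=2|J|$ coordinates, with
$$
\|\nu\|_1\le\sqrt2\,\varepsilon^{-1}e^{\rho(|J|+1)}e^{(4\beta+8)|J|}\le\sqrt2\,\varepsilon^{-1}e^{(b-2)|J|}.
$$

Take two points of $\mathcal B$ on a line in the direction $\nu$, with parameters $s$ and $s'$. Their fields in $J$ agree, except that $h_j$ differs by $s-s'$. The $E$-part of (6) therefore differs by $\pm(s-s')$. Both points have fields in $\Omega_p$, so by (10) the $Z$-part differs by at most $2g^{1/2}|s-s'|\le|s-s'|/2$. The definition of $\mathcal B$ now forces
$$
|s-s'|\le4\delta_pe^{-B_p|J|}.
$$
This argument does not require the segment between the two points to lie in $\Omega_p$.

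The projection of the cube $[-1,1]^N$ along $\nu$ has area $2^{N-1}\|\nu\|_1/\|\nu\|_2$. Conditioning on the remaining coefficients and applying Fubini's theorem gives $\mathbb P(\mathcal B)\le2\delta_pe^{-B_p|J|}\|\nu\|_1$, which proves the claim. ∎

**Lemma 3.** *If $\theta$ is also chosen uniformly, then $\mathcal B$ has probability at most $Cg^{1/200}e^{-2|J|}$.*

*Proof.* Recall that $\varepsilon\ge g^\gamma$. By (9), Lemma 2 gives the bound $3g^{1/100}e^{-2|J|}$ if $p\ge p_0$, or if $|J|\ge\ell_0$, or if $\varepsilon\ge g^{1/100}$.

It remains to treat $|J|<\ell_0$ and $\varepsilon<g^{1/100}$. Let $x$ be the left end of $J$. By (2), (6), and (10), whenever $h\in\Omega_p$,
$$
F^J_S(\sigma)=\operatorname{Re}\big[e^{2\pi i(\theta+xk)}P(e^{2\pi ik})\big]+um+O(g^{1/100}).
$$
Here $P(\zeta)=\sum_{l\in S}(1-2\sigma_l)\zeta^{l-x}$, and $m$ is an integer independent of $\theta$.

The polynomial $P$ is nonzero, has coefficients in $\{0,\pm1\}$, and has degree less than $\ell_0$. There are finitely many such polynomials, so transcendence gives $|P(e^{2\pi ik})|\ge1/C$. A sinusoid with at least this amplitude lies within $Cg^{1/100}$ of a given constant on a set of phases of measure $O(g^{1/200})$. Since $|J|<\ell_0$, the factor $e^{-2|J|}$ can be absorbed into the constant. ∎

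Let $\mathcal G$ be the set of phases for which every interval $\Lambda\subset[-\ell,\ell]$ is non-resonant. It is open. There are at most $4^{|J|}$ choices of $S$ and of the occupations in $J$, and $4e^{-2}<1$. Summing Lemma 3 over $\Lambda,p,J,S,\sigma$ gives
$$
\mathbb E\,|\mathbb T\setminus\mathcal G|\le C(K+1)\,\ell^3g^{1/200}\le g^{2a}.
$$
By Markov's inequality, $|\mathcal G|\ge1-g^a$ with probability at least $1-g^a$. We fix such coefficients from now on. If $x$ is good, every subinterval of $[x-\ell,x+\ell]$ is non-resonant.

Choose a continuous function between $0$ and the indicator of $\mathcal G$, with integral greater than $1-2g^a$. Its averages along an irrational rotation converge uniformly in the starting point. This proves the density statement in part (iii).

When $\varepsilon\ge g^{1/100}$, neither the cosine nor the transcendence assumption has been used. In that range, the cosine in (2) may be replaced by any continuous periodic function.

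## V. Dynamics in the Localized Regime

### A. Good Sites as Barriers

We follow the barrier strategy of Refs. [6–8]. Let $x$ be good and $400\le w\le\ell$. Let $\Lambda$ be the part of $[x-w,x+w]$ inside the chain, and let $U$ be the unitary of (11). Divide the chain into a left zone $j<x-w/2$, a middle zone $|j-x|\le w/2$, and a right zone $j>x+w/2$.

**Lemma 4.** *There is a decomposition into Hermitian operators,*
$$
UHU^\dagger=H_-+H_++R,\qquad\|R\|\le g^{w/50}.
$$
*The operator $H_-$ acts on the left and middle zones, and $H_+$ acts on the middle and right zones. Both commute with every $n_j$ in the middle zone, and hence with each other. The remainder $R$ acts on $\Lambda$ and its neighboring sites.*

*Proof.* Terms of $H$ outside $\Lambda$ are unchanged by $U$. Assign them to $H_-$ or $H_+$ according to their side. Assign a term of $E+Z_K$ to $H_-$ if it avoids the right zone. Assign it to $H_+$ if it meets the right zone but not the left.

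The remaining terms of $Z_K$ have more than $w$ sites, so their total norm is at most $g^{w/20}$. Put them in $R$, together with $V_K$.

A bond joining $\Lambda$ to its left exterior, if there is one, involves $c_{x-w}$, its adjoint, and $n_{x-w}$. Each of these is a single term on at most two sites. Expand $Uc_{x-w}U^\dagger$ and $Un_{x-w}U^\dagger$, and keep only the terms inside the left zone. The bond formed from these truncations and their adjoints goes into $H_-$.

The discarded terms have $|I|\ge w/2+1$. By (12), they contribute at most $2(2g+|u|)g^{w/40-1/20}$ to $\|R\|$. Treat the right bond in the same way. Altogether, $\|R\|\le g^{w/40-2}\le g^{w/50}$. ∎

### B. Proof of the Theorem

*Part (i).* Take $w=\ell$ and $\tau=U^\dagger n_xU$. By (11), $\|\tau-n_x\|\le2g^{1/4}$. By Lemma 4, $\|[H,\tau]\|=\|[R,n_x]\|\le2g^{\ell/50}$. Hence
$$
\|n_x(t)-n_x\|\le4g^{1/4}+2|t|g^{\ell/50},
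$$
which is at most $5g^{1/4}$ for $|t|\le e^\ell$.

*Part (ii).* Both observables commute with $U$, so we may evolve with $UHU^\dagger$. Dropping $R$ changes the evolved $O_1$ by at most $2|t|\|R\|$. Under $H_-+H_+$, the operator $O_1$ evolves by $H_-$ alone, so it continues to commute with $O_2$. This gives the bound $4|t|\|R\|$.

*Part (iii).* At least $3d/4$ of the $d$ intervening sites are good. After increasing $d_0$, a greedy choice gives $N\ge d/(4\ell)$ windows of half-width $\ell$ inside the stretch. They are centered at good sites and are pairwise disjoint and non-adjacent.

Apply the construction of Lemma 4 in all these windows at once. The transformed Hamiltonian is
$$
\sum_{i=0}^NH^{(i)}+\sum_{i=1}^NR_i,\qquad\|R_i\|\le g^{\ell/50}.
$$
Here $H^{(i)}$ extends from the middle zone of window $i$ to that of window $i+1$, except that $H^{(0)}$ and $H^{(N)}$ extend to the ends of the chain. Each is diagonal on the middle zones, so the $H^{(i)}$ commute.

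Pass to the interaction picture for $\sum_iH^{(i)}$. At all times, $R_i$ stays between the middle zones of windows $i-1$ and $i+1$. It can therefore overlap $R_{i'}$ only if $|i-i'|\le2$. The evolved $O_1$ can overlap only $R_1$ and $R_2$, and $O_2$ can overlap only $R_N$.

The Lieb-Robinson iteration for time-dependent interactions [16] bounds the commutator by $2\sum_n(2|t|)^n\kappa_n/n!$. Here $\kappa_n$ is the sum, over chains of $n$ successively overlapping terms that connect the two supports, of the product of their norms. In our case there are at most $5^n$ such chains, and there are none for $n<N/2$. Thus
$$
\|[O_1(t),O_2]\|\le2\sum_{n\ge N/2}\frac{(10g^{\ell/50}|t|)^n}{n!}\le2\exp\Big(10e\,g^{\ell/50}|t|-\frac d{8\ell}\Big).
$$
Since $80e\,\ell\,g^{\ell/50}\le e^{-\ell}$, the claim follows.

*Part (iv).* Take $\Lambda$ to be the whole chain. Condition (7) at step $K$, with $J=\Lambda$, says that the diagonal entries of $E+Z_K$ are separated by at least $\Delta=g^{\gamma+1/50}e^{-b\ell}$. By (11), $\|V_K\|/\Delta\le g^{\ell/5}$.

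The spectrum is therefore simple. With a suitable choice of phase, each eigenvector of $E+Z_K+V_K$ is within $4g^{\ell/5}$ of its own basis vector. Estimating the Hilbert-Schmidt norm, we obtain a diagonalizing unitary $U'$ with
$$
\|U'-1\|\le4\cdot2^{\ell/2}g^{\ell/5}\le g^{\ell/6}.
$$
Put $\mathcal U=U'U$, so that $\|\mathcal U-1\|\le2g^{1/4}$.

The operator $\tau_j$ is within $2g^{\ell/6}$ of $U^\dagger n_jU$. By (12), the terms of the latter that leave $[j-r,j+r]$ have total norm at most $2g^{(r+1)/20}$. This proves the tail bound for $r<\ell$, and the bound is trivial for $r\ge\ell$. Finally, $\tau_j$ is conserved and $\|\tau_j-n_j\|\le4g^{1/4}$, which gives the last claim. ∎

### C. Autocorrelator, Participation Ratio, and Rényi Entropy

We now return to the observables of Ref. [3]. Start from a half-filled configuration $\sigma^0$, and let $\Psi_\sigma(t)$ be the amplitudes of the evolved state. Define
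$$
\chi=\frac1L\sum_j(2\langle n_j(t)\rangle-1)(2\sigma^0_j-1),\qquad\eta=\Big[\binom L{L/2}\sum_\sigma|\Psi_\sigma(t)|^4\Big]^{-1}.
$$
Let $S_2$ be the order-2 Rényi entropy of half the chain, in bits. Let $s_g$ be the binary entropy of $6g^a$, which tends to zero with $g$.

**Corollary.** *In the setting of the theorem, for every even $L\ge d_0$, every phase, every $\sigma^0$, and all $|t|\le\exp(g^{-a})$,*
$$
\chi\ge1-6g^a,\qquad\eta\le4(L+1)\,2^{-(1-s_g)L},\qquad S_2\le2+s_gL .
$$

*Proof.* By part (i) and the density of good sites, the expected number of sites that differ from $\sigma^0$ is at most $(2g^a+5g^{1/4})L\le3g^aL$. This gives the bound on $\chi$.

By Markov's inequality, at least half the probability lies within Hamming distance $6g^aL$ of $\sigma^0$. That ball contains at most $2^{s_gL}$ configurations. The Cauchy-Schwarz inequality gives $\sum_\sigma|\Psi_\sigma|^4\ge2^{-2-s_gL}$. Together with $\binom L{L/2}\ge2^L/(L+1)$, this bounds $\eta$.

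The same argument applies to the diagonal entries of the reduced density matrix. The sum of their squares is a lower bound on the purity, which bounds $S_2$. ∎

These bounds hold sample by sample, so they survive the averages over phases and initial states taken in Ref. [3]. In the ergodic phase described there, $\chi\to0$, $\eta\approx1/2$, and $S_2\approx L/2$.

## VI. Conclusion

We have proved that the signatures of quasiperiodic MBL persist for times $\exp(g^{-a})$ in arbitrarily long chains, for typical analytic potentials within any fixed power of $g$ of the cosine. For most phases they persist forever in chains of length up to $g^{-a}$. The result is asymptotic. The constants are far from optimal, and we do not claim that the theorem reaches the couplings used in simulations.

The result falls short of a proof of the phase proposed in Ref. [3] in two ways. First, it does not cover $\varepsilon=0$. The higher harmonics are used only in Lemma 2. A comparable estimate for the renormalized denominators, obtained by varying only $k$, $\theta$, $u$, and $g$, would remove the need for them.

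Second, at fixed $g$ it does not control the memory beyond time $e^\ell$ as $L\to\infty$. The iteration loses a fixed part of its decay rate at each step, and sufficiently long windows contain resonant bonds. A proof for all times would have to avoid this loss and include the resonant regions in the construction.

## Appendix A: A Product Estimate for the Frequency

We show that the first condition in (3) implies
$$
\sum_{r=1}^n\ln\frac1{\|rk\|_{\mathbb T}}\le(4\beta+8)\,n\qquad(n\ge1). \tag{A1}
$$
Let $q\le n<q'$ be consecutive denominators in the continued fraction of $k$. The standard best-approximation properties give
$$
\|rk\|_{\mathbb T}\ge\|qk\|_{\mathbb T}\ge e^{-\beta q}\quad(1\le r<q'),\qquad\|rk\|_{\mathbb T}\ge\frac1{2q}\quad(1\le r<q).
$$

Split $\{1,\dots,n\}$ into at most $2n/q$ blocks, each of at most $q$ consecutive integers. Within a block, the points $rk$ on the circle are separated by at least $1/(2q)$. On each side of zero, the nearest point is at distance at least $e^{-\beta q}$, and the $i$th point after it is at distance at least $i/(2q)$. Each block therefore contributes at most
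$$
2\beta q+2\sum_{i=1}^q\ln\frac{2q}i\le(2\beta+4)\,q .
$$
Summing over the blocks proves (A1).

## References

[1] D. M. Basko, I. L. Aleiner, and B. L. Altshuler, Ann. Phys. **321**, 1126 (2006).

[2] S. Aubry and G. André, Ann. Israel Phys. Soc. **3**, 133 (1980).

[3] S. Iyer, V. Oganesyan, G. Refael, and D. A. Huse, *Many-body localization in a quasiperiodic system*, Phys. Rev. B **87**, 134202 (2013); arXiv:1212.4159.

[4] M. Schreiber et al., Science **349**, 842 (2015).

[5] S. Sharifan, M. Kiefer-Emmanouilidis, and J. Sirker, *Signatures of slow particle transport in the interacting Aubry-André chain*, arXiv:2610.25557.

[6] B. T. McDonough, M. Lemm, and A. Lucas, *Non-perturbatively slow spread of quantum correlations in non-resonant systems*, arXiv:2510.11831.

[7] Y. Sun, *Slow information spreading in quasi-periodic quantum spin chains*, arXiv:2611.34827.

[8] W. De Roeck, F. Huveneers, B. Meeus, and O. A. Prośniak, *Rigorous and simple results on very slow thermalization, or quasi-localization, of the disordered quantum chain*, arXiv:2308.08462.

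[9] J. Z. Imbrie, J. Stat. Phys. **163**, 998 (2016).

[10] D. S. Borgnia et al., *Many-body localization in one-dimensional spin chains*, arXiv:2612.43760.

[11] W. De Roeck, L. Giacomin, F. Huveneers, and O. Prośniak, *Absence of normal heat conduction in strongly disordered interacting quantum chains*, arXiv:2408.04338.

[12] V. Mastropietro, Commun. Math. Phys. **351**, 283 (2017).

[13] J. Chan, *Method of variations of potential of quasi-periodic Schrödinger equation*, arXiv:math-ph/0510057.

[14] V. Chulaevsky, *Anderson localization for generic deterministic operators*, arXiv:1101.4892; see also arXiv:1402.6869.

[15] J. Pöschel, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) **23**, 119 (1996).

[16] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972); B. Nachtergaele, R. Sims, and A. Young, J. Math. Phys. **60**, 061101 (2019).
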